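\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\IN}{m_{\mathrm{in}}}
\newcommand{\OUT}{m_{\mathrm{out}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\bw}{\overline{\omega}}
\newcommand{\bs}{\overline{\sigma}}

\title{Fully Sparse Matrix Multiplication Below the $m^{4/3}$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
How fast can we multiply two matrices with $\IN$ nonzeros whose product has $\OUT=\IN^r$ nonzeros? Abboud, Bringmann, Fischer and K\"unnemann (SODA 2024) achieved time $\IN^{\sigma(r)+\eps}$, where $\sigma(r)$ is determined by the exponents of dense rectangular matrix multiplication, and conjectured a lower bound for triangle problems under which this is optimal. In terms of $m=\IN+\OUT$ their running time now stands at $m^{4/3+\eps}$, and no progress on dense matrix multiplication can lower it.

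We break this barrier. Boolean matrices, integer matrices, and matrices over fields of positive characteristic can be multiplied in time $O(m^{1.33})$. For small $r$ we lower the exponent from $1+r/3$ to $1+r/4+o(r)$. Over every field we improve the best known exponent for every $r$ between $0$ and the golden ratio; for larger $r$ it is already optimal. The main tools are two ways of encoding a matrix by multivariate polynomials, one of which uses the local decodability of Reed--Muller codes to keep a sparse factor sparse.
\end{abstract}

\section{Introduction}
Let $A$ and $B$ be matrices, given as lists of their $\IN$ nonzero entries, and let $\OUT\le\IN^r$ be the number of nonzero entries of $AB$. Write $\omega(a,b,c)$ for the exponent of multiplying a dense $n^a\times n^b$ matrix by a dense $n^b\times n^c$ matrix. Abboud, Bringmann, Fischer and K\"unnemann~\cite{ABFK} compute $AB$ in time $O(\IN^{\sigma(r)+\eps})$, where $\sigma=\sigma(r)$ is the solution of
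\[
\omega(\sigma-1,\,2-\sigma,\,1+r-\sigma)=\sigma .
\]
Their algorithm is slowest on one specific kind of instance. For $r=1$ this is, with today's bounds on $\omega$, the product of a dense $\sqrt n\times n$ matrix and an $n\times n$ matrix with $n^{3/2}$ nonzeros. Processing the nonzeros one at a time costs $n^2$, and so does treating the second factor as dense. With $m=n^{3/2}$ this is the $m^{4/3}$ barrier, and \cite{ABFK} leave open the following question.

\begin{center}
\emph{Can a dense matrix be multiplied by a sparse one faster than by both of these methods?}
\end{center}

We show that it can.

\subsection{Previous Work}
For the history of the problem we refer to~\cite{ABFK}; see also Table~\ref{tab}. Bennett, Gajulapalli, Golovnev and Warton~\cite{BGGW} gave another randomized algorithm with exponent $\sigma(r)$, and Graia~\cite{Graia} gave a deterministic one over every ring. These algorithms are optimal in the sense that they match the complexity of \emph{input-sparse} rectangular products. It is that complexity which we lower.

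\paragraph{Dense Matrix Multiplication.}
OpenAI~\cite{OAI} proved $\omega(1,1,1)\le 9/4$. Uzna\'nski~\cite{Uzn} extended the argument to rectangular shapes, and Amanov, van den Berg and Zuiddam~\cite{AvdBZ} to all fields. We denote the resulting upper bound by $\bw(a,b,c)$; it is stated in Fact~\ref{fact:dense}. The best exponent known for sparse matrix multiplication is thus
\[
\bs(r)=\min\{\sigma\in[1,1+r/2]:\ \bw(\sigma-1,2-\sigma,1+r-\sigma)\le\sigma\}.
\]
It equals $1+r/3$ for $r\le1$, and it equals $r$ for $r\ge\varphi=(1+\sqrt5)/2$. Since $\sigma(r)\ge\max\{1+r/3,r\}$ always holds, we have $\sigma(1)=4/3$ exactly. (A lower bound of $9/4$ for the square exponent has been announced~\cite{OAIlb}. We do not use it.)

\paragraph{Selected Entries of Thin Products.}
The work closest to ours is that of Alman and Vassilevska Williams~\cite{AV}. They compute a polynomially sparse set of entries of an $N\times D\times N$ product in truly subquadratic time when $D\le N^{0.12}$, and thereby refute the 3SUM and APSP hypotheses. Karingula and Lovett~\cite{KL} simplified the proof, and Majdoddin~\cite{Maj} reached $D\le N^{0.172}$. Up to transposition this is the problem of multiplying a dense matrix by a sparse one. However, the hard instance above has $D=N^{1/2}$, and for no $r$ does the hard instance of~\cite{ABFK} fall into the range of these results.

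\begin{table}[t]
\centering\small
\caption{Exponents of sparse matrix multiplication, up to an additive $\eps$. The second column is in terms of $m=\IN+\OUT$, and the others are in terms of $\IN$.}\label{tab}
\begin{tabular}{llll}
\toprule
Source & Fully sparse & $r\to0$ & $0<r<\varphi$\\
\midrule
Amossen and Pagh~\cite{AP} (Boolean) & $1.4071$ & & \\
\cite{ABFK}, as published & $1.3459$ & $1+0.342r$ & \\
\cite{ABFK,BGGW,Graia} with Fact~\ref{fact:dense} & $4/3$ & $1+r/3$ & $\bs(r)$\\
This paper & $1.33$ & $1+r/4+o(r)$ & less than $\bs(r)$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Our Results: The Fully Sparse Setting}
Throughout, integer entries have polylogarithmically many bits.

\begin{theorem}[Fully Sparse Matrix Multiplication]\label{thm:main}
Boolean matrices, integer matrices, and matrices over any fixed field of positive characteristic can be multiplied in time $O(m^{1.33})$, where $m=\IN+\OUT$.
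\end{theorem}

The Boolean algorithm is deterministic. The other two are randomized, and they become deterministic if $m$ is replaced by an upper bound that is part of the input.

\subsection{The General Bound}
Let $\tau=\tau(r)$ be the solution of $\omega(r/2,\,2-\tau,\,r/2)=\tau$. This is the exponent that the algorithm of~\cite{ABFK} achieves when the output is a dense \emph{square} matrix, so $\tau(r)\le\sigma(r)$. Our second result says that $\sigma(r)$ is not optimal whenever this inequality is strict. It uses no numerical bound on $\omega$.

\begin{theorem}[Arbitrary Rings]\label{thm:rings}
Let $R$ be a ring and let $r\in[0,2]$ satisfy $\sigma(r)>\tau(r)$ over $R$. There is an $\eps>0$ such that matrices over $R$ with $\OUT\le\IN^r$ can be multiplied in deterministic time $O(\IN^{\sigma(r)-\eps})$.
\end{theorem}

\begin{corollary}[The Whole Range]\label{cor:range}
Consider Boolean matrices, integer matrices, or matrices over any fixed field. For every $r\in(0,\varphi)$ there is an $\eps>0$ such that products with $\OUT\le\IN^r$ can be computed in deterministic time $O(\IN^{\bs(r)-\eps})$. For $r\in(0,24/17)$ the same holds with $\sigma(r)$ in place of $\bs(r)$, whatever the true values of $\omega(\cdot,\cdot,\cdot)$ are.
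\end{corollary}

The range $(0,\varphi)$ cannot be extended, since outside it $\bs(r)=\max\{1,r\}$ is the cost of reading the input and writing the output. The constant $\eps$ that we obtain is very small. For small outputs we can save much more: we replace the bound $\IN\OUT^{1/3}$ by roughly $\IN\OUT^{1/4}$.

\begin{theorem}[Small Outputs]\label{thm:small}
For every $\eps>0$ there is an $r_0>0$ such that the following holds for all $r\in(0,r_0]$. Boolean matrices, integer matrices, and matrices over any fixed field of positive characteristic with $\OUT\le\IN^r$ can be multiplied in deterministic time $O(\IN^{1+(1/4+\eps)r})$.
\end{theorem}

\subsection{Technical Overview}
By the reductions of~\cite{ABFK}, it suffices to multiply a dense matrix $A$ by a sparse matrix $B$. View both as block matrices. Each block of $B$ is associated with a bilinear form, and the cost of processing one nonzero of that block is proportional to the rank of the form.

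\paragraph{Shared and Private Products.}
We write each form as a combination of \emph{shared} products, drawn from a short common list, and a few \emph{private} products. This way of organizing the work is due to Alman and Vassilevska Williams~\cite{AV}. We evaluate the shared products on the blocks by dense rectangular matrix multiplication, and the private ones one nonzero at a time. We gain if the common list is much shorter than the number of blocks of $B$, and each form has fewer private products than its rank.

\paragraph{Local Separation.}
Our best splits are for powers of a tensor of Strassen~\cite{Str}, which is not a matrix product. It reshapes one array into a matrix in many different ways and multiplies each of these matrices by its own vector. The separation lemma of~\cite{OAI} (see also~\cite{AvdBZ,Lu}) uses copies of such a tensor to compute ordinary matrix products. But it spreads each entry of $B$ over all copies, which destroys sparsity. We replace its univariate interpolation by the local decoder of a Reed--Muller code, so that each entry is spread only over a line. As in Sch\"onhage's asymptotic sum inequality~\cite{Sch}, the copies made in one round serve as the inputs of the next. This gives Theorems~\ref{thm:main} and~\ref{thm:small}.

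\paragraph{Arbitrary Rings.}
The local decoder needs a finite field. For Theorem~\ref{thm:rings} we instead generalize Sch\"onhage's identity~\cite{Sch} to polynomials of high degree. We encode many matrix products in one product of two polynomials. Along a suitable family of subspaces one of the matrix products has full degree and all others have lower degree, so their interference has small rank. The shared products then fit into a dense product of a more balanced shape than the original one, which is cheaper when $\sigma(r)>\tau(r)$.

\subsection{Some Applications}
The following consequences use reductions from~\cite{ABFK}.

\paragraph{All-Edges Triangle.}
In a tripartite graph with parts of sizes $\sqrt n,n,n$ and $n^{3/2}$ edges, we can count the triangles through every edge between the small part and a given large part in time $O(n^{1.995})$. This settles the special case singled out in the conclusion of~\cite{ABFK}. Theorem~\ref{thm:rings} refutes their \textsc{PS-AE-Triangle} hypothesis at the parameters used in their hardness proof, for every $r$ with $\sigma(r)>\tau(r)$. For much thinner parameters the hypothesis already fails by~\cite{AV}.

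\paragraph{Transitive Closure and Error Correction.}
A transitive closure with $m$ edges can be computed in deterministic time $\tO(m^{1.33})$. Given integer matrices $A,B,\widetilde C$ with $m$ nonzeros such that $\widetilde C$ differs from $AB$ in at most $m^r$ entries, we can correct $\widetilde C$ in time $O(m^{1+(1/4+\eps)r})$ when $r\le r_0(\eps)$.

\subsection{Outline}
Section~\ref{sec:prelim} collects the results we use. Section~\ref{sec:split} turns splits into algorithms, and Section~\ref{sec:sep} proves the local separation lemma. Section~\ref{sec:explicit} proves Theorems~\ref{thm:main} and~\ref{thm:small}. Section~\ref{sec:rings}, which is independent of the two preceding sections, proves Theorem~\ref{thm:rings} and Corollary~\ref{cor:range}. Section~\ref{sec:concl} describes what remains open.

\section{Preliminaries}\label{sec:prelim}
Logarithms are to base $2$, and $\tO$ hides factors polylogarithmic in $m$. We use the word RAM with unit-cost ring operations. A product of an $x\times y$ and a $y\times z$ matrix has \emph{shape} $(x,y,z)$. We round dimensions up and pad with zeros where needed. Boolean products are computed over $\Z$. Over $\Z$ we let $\omega$ denote the exponent over $\mathbb Q$, since clearing denominators costs only a polylogarithmic factor.

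\paragraph{Dense Matrix Multiplication.}
We use the following standard properties; see~\cite[Sections 2 and 4]{ABFK}. The function $\omega$ is continuous, nondecreasing, symmetric and convex. It lies between the largest sum of two arguments and the sum of all three, and it is strictly below the latter if all arguments are positive. Raising one argument by $\eps$ raises $\omega$ by at most $\eps$. The function $\sigma-\omega(\sigma-1,2-\sigma,1+r-\sigma)$ is strictly increasing on $[1,1+r/2]$, and
\[
\max\{1+r/3,\,r\}\le\sigma(r)\le1+r/2 .
\]
The function $\tau-\omega(r/2,2-\tau,r/2)$ is also strictly increasing and has a zero in $[1,1+r/2]$. Hence $\tau(r)$ is well defined, and $\sigma=\sigma(r)$ exceeds $\tau(r)$ if and only if
\begin{equation}\label{eq:star}
\omega(r/2,\,2-\sigma,\,r/2)<\sigma .
\end{equation}

\begin{fact}[\cite{OAI,Uzn}, {\cite[Theorem 1.2]{AvdBZ}}]\label{fact:dense}
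Over every field $\omega\le\bw$, where $\bw$ is the symmetric function given for $a=\min\{a,b,c\}$ by
\[
\bw(a,b,c)=\begin{cases}
b+c&\text{if }a(b+c)\le bc,\\[2pt]
\dfrac{(ab+bc+ca)^2}{4abc}=b+c+\dfrac{(a(b+c)-bc)^2}{4abc}&\text{otherwise.}
\end{cases}
\]
\end{fact}

\begin{lemma}\label{lem:thin}
Over a field or over $\Z$, for all $\eps,C>0$ there is a $C'$ with the following property. If $n_1,n_2\le\Delta^C$ and $N\ge\Delta^{C'}$, then a product with dimensions $n_1,n_2,N$, in any order, takes time $\tO(N\max\{n_1,n_2\}\Delta^\eps)$.
\end{lemma}
\begin{proof}
Let $n=\max\{n_1,n_2\}$, $k=\lceil C/\eps\rceil$ and $C'=Ck$. Cut the long dimension into pieces of length $n^k$. Since $\bw(1,1,k)=k+1+1/(4k)$, each piece takes time $O(n^{k+1+1/k})$, and $n^{1/k}\le\Delta^\eps$.
\end{proof}

\paragraph{Sparse Matrix Multiplication.}
The \emph{input-sparse problem} with parameters $m$ and $r$ is to compute a product of shape $(x,y,z)$ with $xz\le m^r$ whose factors have at most $m$ nonzeros.

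\begin{lemma}[Densification {\cite[Lemmas 3.1 and 3.11]{ABFK}}, {\cite[Theorem 1.1]{Graia}}]\label{lem:dens}
Let $r\in(0,2]$ and $t\ge\max\{1,r\}$, and suppose that the input-sparse problem over a ring $R$ is in deterministic time $O(m^t)$. Then products over $R$ with $\IN\le m$ and $\OUT\le m^r$ can be computed in time $O(m^{t+\eps})$, for every $\eps>0$. The algorithm is deterministic if $m$ is given or if the matrices are Boolean, and it is randomized otherwise.
\end{lemma}

These reductions only add up rows of $A$ and columns of $B$, so integer entries remain short.

We always begin with the usual heavy/light step~\cite{YZ,ABFK}. By transposing, assume $x\le z$. Given a threshold $\Delta$, the columns of $A$ with at most $\Delta$ nonzeros are multiplied with their rows of $B$ directly, in total time $\tO(m\Delta)$. At most $m/\Delta$ columns remain, and if any remain then $x>\Delta$. After padding, we are left with a \emph{heavy instance}:
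\begin{equation}\label{eq:heavy}
\Delta\le x\le m^{r/2},\qquad y=m/\Delta,\qquad z=m^r/x,\qquad B\text{ has at most $m$ nonzeros.}
\end{equation}
From here on we treat $A$ as dense.

\paragraph{Finite Fields.}
In Theorems~\ref{thm:main} and~\ref{thm:small} we may assume that $R$ is an algebra over a finite field $\F$ of size $p^e$, where $p=\tO(1)$ is a prime and $e$ is ours to choose, as long as $p^e\le m^{1/3}$. Indeed, if $R$ is a field of characteristic $p$, we pass to $R\otimes_{\F_p}\F$. If $R=\Z$, we first reduce modulo polylogarithmically many primes of polylogarithmic size, and we use Chinese remaindering at the end. Dense products over the new ring reduce to $e^2$ dense products over the original one. All this costs a polylogarithmic factor.

\section{Shared and Private Products}\label{sec:split}
Let $R$ be an algebra over a commutative ring $\mathcal O$.

\begin{definition}[System]
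A \emph{system} $T$ is a finite family of bilinear forms $T_\beta=\sum_{\alpha,\nu}t_{\alpha\beta\nu}X_\alpha Z_\nu$ over~$\mathcal O$. An \emph{instance} of $T$ with \emph{block shape} $(x,y,z)$ consists of $x\times y$ matrices $A_\alpha$ and $y\times z$ matrices $B_\beta$ over $R$. The task is to compute all $C_\nu=\sum_{\alpha,\beta}t_{\alpha\beta\nu}A_\alpha B_\beta$.
\end{definition}

For example, let $\langle x_0,y_0,z_0\rangle$ be the system of forms $T_{k,j}=\sum_{i\in[x_0]}X_{i,k}Z_{i,j}$, for $k\in[y_0]$ and $j\in[z_0]$. Its instances with block shape $(x,y,z)$ are the matrix products of shape $(x_0x,y_0y,z_0z)$.

\begin{definition}[Split]
A \emph{product} is a bilinear form $U(X)V(Z)$ with $U$ and $V$ linear. A \emph{$(P,f,q)$-split} of $T$ consists of $P$ \emph{shared} products and, for each $\beta$, a representation of $T_\beta$ as a linear combination of at most $f$ shared products plus a sum of at most $q$ products \emph{private} to $\beta$.
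\end{definition}

A split comes with two linear maps. The \emph{encoding} evaluates the first factor $U$ of every shared or private product. The \emph{decoding} is the transpose of the map that evaluates every second factor~$V$.

\begin{lemma}\label{lem:split}
Given a $(P,f,q)$-split of $T$, an instance with block shape $(x,y,z)$ and at most $m$ nonzeros in the blocks $B_\beta$ can be solved with $xy$ encodings, $xz$ decodings, $P$ dense products of shape $(x,y,z)$, and additional time $\tO(m(f+qx))$.
\end{lemma}
\begin{proof}
Encoding at each of the $xy$ positions gives the blocks $U(A)$. Consider a shared product $UV$ that has coefficient $\lambda_\beta$ in $T_\beta$. We form $\sum_\beta\lambda_\beta B_\beta$ and compute $M=U(A)\cdot\sum_\beta\lambda_\beta B_\beta$ as a dense product. Each nonzero enters at most $f$ of these sums. For a product $UV$ private to $\beta$, we compute $M=U(A)B_\beta$ with $x$ multiplications per nonzero of $B_\beta$. By bilinearity, $C_\nu$ is the sum over all products of $M$ times the coefficient of $Z_\nu$ in $V$. This is one decoding at each of the $xz$ positions.
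\end{proof}

\section{Local Separation}\label{sec:sep}
Let $\cQ$ be an indexed family of $k$-element subsets of a set of $L$ \emph{slots}. The system $T^{\cQ}$ has variables $X_\rho$ for $\rho\in\{1,2\}^L$, and $Z_{Q,i}$ for $Q\in\cQ$ and $i\in\{1,2\}^Q$. Its forms are
\[
T_{Q,\eta}=\sum_{i\in\{1,2\}^Q}X_{(i,\eta)}Z_{Q,i}\qquad\big(Q\in\cQ,\ \eta\in\{1,2\}^{[L]\setminus Q}\big).
\]
Thus an instance asks for the blocks $C_{Q,i}=\sum_\eta A_{(i,\eta)}B_{Q,\eta}$. Each $Q$ reads the same array $A$ as a matrix, with the slots in $Q$ indexing rows and the other slots indexing columns. For $L=0$ and $\cQ=\{\emptyset\}$ this is an ordinary matrix product. For families on disjoint sets of slots, $\cQ\times\cQ_0$ is the family of unions $Q\cup Q_0$. The \emph{size} of an instance is the number of entries of its $A$- and $C$-blocks plus the number of nonzeros of its $B$-blocks.

\begin{lemma}[Local Separation]\label{lem:sep}
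Let $R$ be an algebra over a field $\F$ of size $s$, let $D\ge2$ be a constant, and let $n=s^{D-1}$. Let $\cQ_0$ be a family of $\ell\le\lfloor s/D\rfloor^D$ sets of size $k_0$ on $L_0$ new slots. Then $\ell$ instances of $T^{\cQ}$ with block shape $(2^{k_0}x,\,2^{L_0-k_0}y,\,nz)$ reduce to $s^D$ instances of $T^{\cQ\times\cQ_0}$ with block shape $(x,y,z)$. The total number of nonzeros in the $B$-blocks grows by a factor of at most $s$. The reduction takes time $\tO(s)$ times the total size of the new instances.
\end{lemma}
\begin{proof}
Index the given instances by $Q_0\in\cQ_0$. In instance $Q_0$, cut each $A$-block into subblocks, with rows indexed by $i_0\in\{1,2\}^{Q_0}$ and columns indexed by $\eta_0\in\{1,2\}^{[L_0]\setminus Q_0}$. Since $(i_0,\eta_0)$ is a string on the new slots, these subblocks form an array $\widehat A^{Q_0}$ indexed by strings on all slots. Cut each $B$-block into subblocks $B^{Q_0}_{Q,\eta}[\eta_0,v]$, where $v$ ranges over the $n$ vectors in $\{1\}\times\F^{D-1}$. We have to compute
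\begin{equation}\label{eq:goal}
C^{Q_0}_{Q,i}[i_0,v]=\sum_{\eta,\eta_0}\widehat A^{Q_0}_{(i,\eta,i_0,\eta_0)}\,B^{Q_0}_{Q,\eta}[\eta_0,v].
\end{equation}

Choose $\Lambda\subseteq\F$ of size $\lfloor s/D\rfloor$ and distinct points $u_{Q_0}\in\Lambda^D$. Let $A(u)$ be an array-valued polynomial, of degree less than $|\Lambda|$ in each of its $D$ variables, with $A(u_{Q_0})=\widehat A^{Q_0}$ for all $Q_0$. Its total degree is at most $s-2$. Since $\sum_{\lambda\in\F}\lambda^j=0$ for $0\le j\le s-2$, we have the standard local decoding identity (see~\cite{Yek})
\begin{equation}\label{eq:rm}
\sum_{\lambda\in\F\setminus\{0\}}A(u_{Q_0}+\lambda v)=-\widehat A^{Q_0}.
\end{equation}
For fixed $Q_0$, the $n$ punctured lines $\{u_{Q_0}+\lambda v:\lambda\ne0\}$ are pairwise disjoint.

We create one instance for each $u\in\F^D$. Its $A$-array is $A(u)$. Its $B$-block with index $(Q\cup Q_0,(\eta,\eta_0))$ is $B^{Q_0}_{Q,\eta}[\eta_0,v]$ if $u$ lies on the punctured line through $u_{Q_0}$ with direction $v$, and it is zero if $u$ lies on none of these lines. Now sum the output blocks with index $(Q\cup Q_0,(i,i_0))$ over one such line. The $B$-blocks involved are constant along the line, so by~\eqref{eq:rm} the sum is the negative of~\eqref{eq:goal}.

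Every nonzero is copied $s-1$ times, and every new output entry is read at most once. Interpolating and evaluating $A(u)$ one variable at a time takes $O(s^{D+1})$ operations per entry of the array.
\end{proof}

\section{The Explicit Algorithms}\label{sec:explicit}
\subsection{The Fully Sparse Setting}
We first split the system in which all $k$-subsets of $4k$ slots occur. It has roughly $75.85^k$ forms, each of rank $2^k$.

\begin{lemma}\label{lem:strassen}
Let $k$ be even, let $0\le d\le k/4$ be an integer, and let $\cQ$ consist of all $k$-subsets of $L=4k$ slots. Over $\Z$, the system $T^{\cQ}$ has a $(P,f,q)$-split with
\[
P\le(625/8)^k\,2^{-d},\qquad f\le3^k,\qquad q\le2^{k/2}\,4^d .
\]
Up to factors polynomial in $k$, the split can be constructed in time $2^{9k}$, encoded in time $81^k$, and decoded in time $215^k$.
\end{lemma}
\begin{proof}
Identify $(Q,i)$ with the string in $\{1,2,*\}^L$ that equals $i$ on $Q$ and $*$ elsewhere. Set $Z_\nu=0$ for all other strings $\nu\in\{1,2,*\}^L$. On a single slot define
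\[
G=X_1Z_1+X_2Z_2,\qquad \Pi_0=(X_1+X_2)Z_*,\qquad \Pi_j=X_j(Z_*+Z_j)\quad(j=1,2).
\]
Then $G=\Pi_1+\Pi_2-\Pi_0$, which is the identity behind Strassen's tensor~\cite{Str}. For $w\in\{0,1,2\}^L$, the tensor product $\Pi_w=\bigotimes_p\Pi_{w_p}$ is a product.

By definition, $T_{Q,\eta}$ is the tensor product of $G$ on the slots in $Q$ and $X_{\eta_p}Z_*$ on the slots $p\notin Q$. Replacing $X_{\eta_p}Z_*$ by $\Pi_{\eta_p}$ only adds terms whose $Z$-string has more than $k$ letters other than $*$, and these terms vanish. Therefore
\begin{equation}\label{eq:expand}
T_{Q,\eta}=G^{\otimes Q}\otimes\Pi_\eta=\sum_{w\in\{0,1,2\}^Q}(-1)^{\text{number of zeros in }w}\;\Pi_{(w,\eta)} .
\end{equation}

\emph{Shared products.} These are the $\Pi_w$ for which $w\in\{0,1,2\}^L$ has at most $k-d$ zeros. Weighting each string by $2^{-\text{number of zeros}}$ shows that there are at most $2^{k-d}(5/2)^{4k}=(625/8)^k2^{-d}$ of them. Partition $Q$ into $k/2$ pairs, and call a pair \emph{active} in a term of~\eqref{eq:expand} if $w$ is not $00$ on it. A term with at least $d$ active pairs is shared. There are at most $3^k$ such terms.

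\emph{Private products.} The terms whose set of active pairs is exactly $I$ sum to the tensor product of $G\otimes G-\Pi_0\otimes\Pi_0$ on the pairs in $I$, of $\Pi_0\otimes\Pi_0$ on the other pairs, and of $\Pi_\eta$. Multiply out the differences and sum over all $I$ with $|I|<d$. The result is an integer combination of forms that have $G\otimes G$ on a set $I'$ of fewer than $d$ pairs, $\Pi_0\otimes\Pi_0$ on the other pairs, and $\Pi_\eta$ outside $Q$. Each such form is a sum of $4^{|I'|}$ products, and there are at most $2^{k/2}$ sets $I'$. Hence $q\le2^{k/2}4^d\le2^k$.

\emph{Encoding and decoding.} We absorb the integer coefficients into the second factors. Every first factor is then a tensor product of the forms $X_1$, $X_2$ and $X_1+X_2$. All $3^L=81^k$ such forms can be evaluated one slot at a time (Yates's algorithm).

The number of forms $T_{Q,\eta}$ is $\binom{4k}k8^k\le(2048/27)^k$, so there are at most $(4096/27)^k$ private products. The second factor of a private product involves $Z_j=(Z_*+Z_j)-Z_*$ on at most $2d\le k/2$ slots. It is therefore a combination of at most $2^{k/2}$ second factors of products $\Pi_w$. To decode, we first add each private value to the corresponding entries of a table indexed by $w$. This takes at most $(\sqrt2\cdot4096/27)^k\le215^k$ steps. We then apply Yates's algorithm to the table. The whole split can be listed in $O(3^k)$ steps per form, up to polynomial factors, which is within the claimed time.
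\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:dens}, it suffices to solve the input-sparse problem with $r=1$ in time $\tO(m^{1.33-\gamma})$ for some $\gamma>0$. We take $\gamma$ sufficiently small; the constants in the terms $O(\gamma)$ below are absolute. Let $\Delta=m^{0.33-\gamma}$. The heavy instance~\eqref{eq:heavy} has shape $(m^a,\,m^{0.67+\gamma},\,m^{1-a})$ with $0.33-\gamma\le a\le1/2$.

If $a\ge0.341$ we use dense matrix multiplication. By convexity and symmetry,
\[
\omega(a,0.67,1-a)\le\bw(0.341,\,0.67,\,0.659)<1.3293 .
\]
So assume $a<0.341$.

\medskip\noindent\emph{Step 1: Separation.}
Let $D=\lceil1/\gamma\rceil+1$. Choose $\F$ so that $s=|\F|=\tO(1)$ is sufficiently large in terms of~$D$. Let $k_0$ be maximal with $\ell:=\binom{4k_0}{k_0}\le\lfloor s/D\rfloor^D$, and let $\cQ_0$ consist of all $k_0$-subsets of $4k_0$ slots. Consecutive values of $\binom{4k_0}{k_0}$ differ by a factor less than $10$, so $s^{D-1}\le\ell\le s^D$. Moreover $\ell\ge(256/27)^{k_0}/(4k_0+1)$ and $4k_0+1\le s$. With $n=s^{D-1}$ we obtain
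\[
(256/27)^{k_0}/s^2\ \le\ \ell/s\ \le\ n\ \le\ \ell\ \le\ 16^{k_0}.
\]
Let $j$ be the largest even number with $k:=jk_0\le0.08\log m$. Then $2^k$ equals $m^{0.08}$ up to a polylogarithmic factor, and $s^j\le2^{4k/(D-1)}\le m^\gamma$.

Start with our product and $\ell-1$ zero instances, and perform $j$ rounds. In each round, group the instances into batches of $\ell$ and apply Lemma~\ref{lem:sep} to every batch, using a new copy of $\cQ_0$. Then pad the $s^D\le s\ell$ instances obtained from each batch to $s\ell$ instances.

This produces $\ell s^j=\tO(m^\gamma)$ instances with at most $m^{1+\gamma}$ nonzeros in their $B$-blocks in total. Their family consists of $k$-subsets of $4k$ slots. By adding zero $B$-blocks we may assume that it contains all $k$-subsets. Since $0.08\log(256/27)>0.2596$, the block shape $(x',y',z')$ satisfies
\[
x'=O(x/2^k)=\tO(m^{a-0.08}),\qquad y'=\tO(m^{0.43+\gamma}),\qquad z'=\tO(m^{0.7404-a+2\gamma}).
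\]
In each round the number of $A$-entries of an instance stays the same, and the number of its $C$-entries grows by a factor $\ell/n\le s$. So Step~1 takes time $m^{O(\gamma)}(xy+xz+m)\le m^{1.011+O(\gamma)}$.

\medskip\noindent\emph{Step 2: Splitting.}
Apply Lemma~\ref{lem:split} to each instance, using the split from Lemma~\ref{lem:strassen} with
\[
d=\big\lfloor k/4-\tfrac12(a-0.33+3\gamma)\log m\big\rfloor .
\]
The range of $a$ ensures that $0\le d\le k/4$. Constructing the split takes time $\tO(m^{0.72})$. The remaining costs, summed over all instances, are as follows.
\begin{itemize}
\item We have $q\le2^km^{0.33-a-3\gamma}$, and thus $qx'=O(m^{0.33-3\gamma})$. Also $f\le3^k\le m^{0.13}$. The additional time in Lemma~\ref{lem:split} is therefore $\tO(m^{1.33-2\gamma})$.
\item We have $81^k\le m^{0.51}$ and $x'y'\le m^{0.691+O(\gamma)}$. Encoding takes time $m^{1.201+O(\gamma)}$.
\item We have $215^k\le m^{0.62}$ and $x'z'\le m^{0.6604+O(\gamma)}$. Decoding takes time $m^{1.2804+O(\gamma)}$.
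\item Since $0.08\,(\log(625/8)-1/4)<0.48302$, the dense products take time $m^{F(a)+O(\gamma)}$, where
\[
F(a)=0.48302+\tfrac12(a-0.33)+\omega(a-0.08,\ 0.43,\ 0.7404-a).
\]
\end{itemize}
The function $F$ is convex, so up to $O(\gamma)$ it suffices to bound it at $0.33$ and $0.341$. By Fact~\ref{fact:dense},
\begin{align*}
F(0.33)&\le0.48302+0.8404+\frac{(0.2101-0.176472)^2}{0.176472}<1.32983,\\
F(0.341)&\le0.48852+0.8294+\frac{(0.216474-0.171742)^2}{0.179298}<1.32909 .
\end{align*}
For small enough $\gamma$, every term is $\tO(m^{1.33-\gamma})$.
\end{proof}

\subsection{Small Outputs}
When $\OUT$ is small, the inner dimension is huge compared with the other two. We can then afford many slots, and choose sets that hardly overlap.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Assume $\eps<1/3$ and let $\Delta=m^{r/4}$. We solve the heavy instance in time $\tO(m\Delta^{1+2\eps})$, which suffices by Lemma~\ref{lem:dens}. Its shape satisfies $\Delta\le x\le\Delta^2$, $y=m/\Delta$ and $z=\Delta^4/x$. All exponents hidden in $\Delta^{O(1)}$ below depend only on $\eps$. By taking $r_0$ small we may therefore assume that $m$ exceeds each such quantity.

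\medskip\noindent\emph{The family.}
Let $\ell=\lceil\Delta\rceil$, $K=\lceil\log\Delta\rceil$ and $k=\lceil\log(x/\Delta)\rceil\le K$. Choose $\delta\in(0,1/2)$ with binary entropy less than $\eps$, and let $L=\lceil8^{1/\delta}\rceil K$. A random $K$-subset of $[L]$ meets a fixed $K$-subset in more than $\delta K$ elements with probability at most $2^K(K/L)^{\delta K}\le4^{-K}$. So in time $\Delta^{O(1)}$ we can greedily find $\ell$ sets of size $K$ whose pairwise intersections have size at most $\delta K$. This is a Nisan--Wigderson design~\cite{NW}. Shrink each set to size $k$, and call the resulting indexed family $\cQ$.

\medskip\noindent\emph{Step 1: Separation.}
Let $D=\lceil1/\eps\rceil$, and let $s=|\F|$ be the least power of $p$ with $\lfloor s/D\rfloor^D\ge\ell$. Then $s=\tO(\Delta^{1/D})$ and $n=s^{D-1}\ge\Delta^{1-\eps}$. Cutting the inner dimension into $\ell$ parts writes $AB$ as a sum of $\ell$ products. Apply Lemma~\ref{lem:sep} to them once. In time $\tO(m\Delta^{1+\eps})$ we obtain $\tO(\Delta)$ instances of $T^{\cQ}$, with $\tO(m\Delta^\eps)$ nonzeros in their $B$-blocks in total, and with block shape
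\[
x'=O(\Delta),\qquad y'=\Theta\big(y/(\ell\,2^{L-k})\big),\qquad \Delta\le z'=O(\Delta^{3+\eps}/x).
\]

\noindent\emph{Step 2: Splitting.}
The shared products are $S_\rho=X_\rho\sum_{Q'\in\cQ}Z_{Q',\rho|_{Q'}}$ for $\rho\in\{1,2\}^L$. They satisfy
\[
T_{Q,\eta}=\sum_{i\in\{1,2\}^Q}S_{(i,\eta)}-\sum_{i\in\{1,2\}^Q}X_{(i,\eta)}\sum_{Q'\ne Q}Z_{Q',(i,\eta)|_{Q'}} .
\]
Each term of the innermost sum depends on at most $\delta K$ coordinates of $i$. That sum can thus be written as $\sum_JV_J(Z)\prod_{j\in J}(i_j-1)$ with linear forms $V_J$, where $J$ ranges over the subsets of $Q$ of size at most $\delta K$. Each $J$ contributes one private product. We obtain a split with $P=2^L$, $f=2^k\le2\Delta$ and $q=O(\Delta^\eps)$. Its total number of products is
\[
W=2^L+q\,\ell\,2^{L-k}=O(\ell\,2^{L-k}\Delta^\eps).
\]

We apply Lemma~\ref{lem:split}. Constructing the split and all decodings take time $\Delta^{O(1)}$. The additional time is $\tO(m\Delta^{1+2\eps})$. For small $r_0$, the dimension $y'$ is large enough for Lemma~\ref{lem:thin} to apply to the remaining two tasks. The dense products take total time
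\[
\tO(\Delta\cdot2^L\cdot y'z'\Delta^\eps)=\tO(2^k\,y\,z'\Delta^\eps)=\tO(m\Delta^{1+2\eps}).
\]
The encodings of one instance form a single product of shape $(W,2^L,x'y')$. They take total time
\[
\tO(\Delta\cdot Wx'y'\Delta^\eps)=\tO(\Delta^{2+2\eps}y)=\tO(m\Delta^{1+2\eps}).\qedhere
\]
\end{proof}

\section{Arbitrary Rings}\label{sec:rings}
\subsection{A Split with Few Shared Products}
The following system has nearly $n^3$ forms, and we split it with little more than $n^2$ shared products.

\begin{lemma}\label{lem:poly}
For every integer $D\ge3$ there are a prime $p$, a constant $\eps_D>0$ and a geometric progression of integers $n$ with the following property. For some $x_0\le n^{O(1)}$, the system $\langle x_0,\,n,\,n^{2-2/D}\rangle$ has a $(P,P,q)$-split over the ring $\Z[\zeta_p]$ of $p$-th cyclotomic integers with
\[
P\le n^{2+4/D},\qquad q\le x_0\,n^{-\eps_D}.
\]
The split can be constructed in time $n^{O(1)}$.
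\end{lemma}
\begin{proof}
Let $g=(6D^2)^{D+1}$, $h=2D^2g$ and $e=D(g-1)\le h/(2D)$, and let $p\ge3h$ be prime. The $p$ elements $1+\zeta_p+\dots+\zeta_p^{j-1}$, for $0\le j<p$, have invertible differences, so we can interpolate on them. Let $\Lambda$ consist of $g$ of them. For $\theta\in\Lambda^D$, let $L_\theta$ be the product of univariate Lagrange polynomials that is $1$ at $\theta$ and $0$ on the rest of $\Lambda^D$. It has total degree $e$.

\medskip\noindent\emph{One block of variables.}
Take variables $w$ and $v=(v_1,\dots,v_D)$. For $\theta,\eta\in\Lambda^D$ and $0\le i<h$ define the polynomials
\[
\psi_{\theta,i}=\begin{cases}w^iL_\theta(v/w)&\text{if }i\ge e,\\ w^i&\text{if }i<e,\end{cases}
\qquad\qquad
\xi_{\theta,\eta,i}=w^{h-1-i}L_\eta(v-\theta w).
\]
Restrict them to the line $v=\eta+\theta w$. Then $\xi_{\theta,\eta',i}$ becomes $w^{h-1-i}$ if $\eta'=\eta$, and $0$ otherwise. The polynomial $\psi_{\theta',i}$ becomes a polynomial in $w$ of degree at most $i$. Its coefficient of $w^i$ is $0$ if $\theta'\ne\theta$ and $i\ge e$, and it is $1$ otherwise.

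\medskip\noindent\emph{Many blocks.}
Let $t$ be a large multiple of $h$, and let $n=g^{Dt}$. Take $t$ blocks of variables. From now on $\theta,\eta\in(\Lambda^D)^t$ and $i\in\{0,\dots,h-1\}^t$ are strings, and $\psi_{\theta,i}$ and $\xi_{\theta,\eta,i}$ are the products of the above polynomials over the blocks. Write $|i|$ for the sum of the entries of $i$.

A Hamming ball of radius $t/D$ in $(\Lambda^D)^t$ has at most $(2g)^t$ elements. So we can greedily choose a set $\Theta$ of $g^{(D-2)t}=n^{1-2/D}$ strings with pairwise distance at least $t/D$. Let $I$ be the set of strings $i$ in which every value occurs exactly $t/h$ times. Each $i\in I$ has $|i|=E:=(h-1)t/2$, and at most $t/(2D)$ of its entries are below $e$. Let
\[
J=\{j\in\{0,\dots,h-1\}^t:\ |j|\le E-t/(2D)\}.
\]
We have $|I|\ge h^t/(t+1)^h$, and Hoeffding's inequality gives $|J|\le h^t\exp(-t/(2D^2h^2))$. Hence $|J|^2\le|I|^2n^{-\eps_D}$ for some $\eps_D>0$ and all large $t$.

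Fix $\theta\in\Theta$ and $\eta$, and restrict each block to its line. For $i\in I$:
\begin{enumerate}
\item[(a)] $\psi_{\theta,i}$ becomes $w^i$ plus monomials of total degree less than $E$.
\item[(b)] For $\theta'\in\Theta\setminus\{\theta\}$, the polynomial $\psi_{\theta',i}$ becomes a combination of monomials $w^j$ with $j\in J$. This is because its degree drops in at least $t/D-t/(2D)$ blocks.
\end{enumerate}
Let $\langle F\rangle_{\theta,\eta}$ be the coefficient of $(w_1\cdots w_t)^{h-1}$ in the restriction of a polynomial $F$. By (a) and~(b), for $i,i'\in I$ and $\theta'\in\Theta$,
\begin{equation}\label{eq:dual}
\langle\xi_{\theta,\eta',i}\,\psi_{\theta',i'}\rangle_{\theta,\eta}=
\begin{cases}1&\text{if }(\theta',\eta',i')=(\theta,\eta,i),\\0&\text{otherwise.}\end{cases}
\end{equation}

\noindent\emph{The split.}
Let $x_0=|I|^2$. Index the three dimensions of $\langle x_0,n,n^{2-2/D}\rangle$ by $(i,i')\in I^2$, by $\eta$, and by $(\theta,\eta')$ with $\theta\in\Theta$. Take a second copy $(w',v')$ of all variables, and mark polynomials in these variables with a prime. Define
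\[
U_\theta=\sum_{\eta,i,i'}X_{(i,i'),\eta}\;\xi_{\theta,\eta,i}\,\psi'_{\theta,i'},\qquad
V_\theta=\sum_{\eta',i,i'}Z_{(i,i'),(\theta,\eta')}\;\psi_{\theta,i}\,\xi'_{\theta,\eta',i'},
\]
and let $U=\sum_{\theta\in\Theta}U_\theta$ and $V=\sum_{\theta\in\Theta}V_\theta$.

Fix $\beta=(\eta,(\theta,\eta'))$. Let $\Phi$ apply $\langle\cdot\rangle_{\theta,\eta}$ to the unprimed variables and $\langle\cdot\rangle_{\theta,\eta'}$ to the primed ones. By~\eqref{eq:dual} we have $\Phi(U_\theta V_\theta)=T_\beta$. For $\theta'\ne\theta$, the same equation gives $\Phi(U_\theta V_{\theta'})=0$ through the unprimed variables and $\Phi(U_{\theta'}V_\theta)=0$ through the primed ones. Therefore
\[
T_\beta=\Phi(UV)-\Phi\big((U-U_\theta)(V-V_\theta)\big).
\]

The polynomial $UV$ has degree less than $3h$ in each of its $2(D+1)t$ variables. So $\Phi(UV)$ is a linear combination of the values of $UV$ on a fixed grid with $3h$ points per variable. These values are our shared products. Their number is
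\[
(6D^2g)^{2(D+1)t}=g^{2(D+2)t}=n^{2+4/D}.
\]

By (b), the restriction of $U-U_\theta$ contains only monomials whose $w'$-exponent lies in $J$, and the restriction of $V-V_\theta$ contains only monomials whose $w$-exponent lies in $J$. For a pair of monomials that contributes to $\Phi$, these two exponents determine the other two. The second term is therefore a sum of at most $|J|^2$ products, which we take as the private ones. All objects in the construction have size $n^{O(1)}$ and can be computed directly.
\end{proof}

\subsection{The Algorithm}
We pack the shared products into larger dense products, using the classical construction of Ruzsa and Szemer\'edi~\cite{RS}.

\begin{lemma}\label{lem:pack}
Over any ring, $n^{2-o(1)}$ products of shape $(x,y,z)$ can be read off from one product of shape $(3nx,3ny,3nz)$.
\end{lemma}
\begin{proof}
Let $S\subseteq[n]$ be a set of size $n^{1-o(1)}$ without three-term progressions~\cite{Beh}. For $(i,u)\in[n]\times S$, put one pair of factors into block $(i,i+u)$ of the left matrix and block $(i+u,i+2u)$ of the right matrix. Block $(i,i+2u)$ of the result is their product, because $u'+u''=2u$ with $u',u''\in S$ forces $u'=u''=u$.
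\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rings}]
Let $\sigma=\sigma(r)$ and $(a,b,c)=(\sigma-1,\,2-\sigma,\,1+r-\sigma)$, so that $a+b=1$, $a+c=r$ and $\omega(a,b,c)=\sigma$. We have $a\le c$, and~\eqref{eq:star} excludes equality. Hence $b>0$. Also $\sigma>\tau(r)\ge\max\{1,r\}$, so $a>0$. By~\eqref{eq:star} and convexity there is a $\kappa\in(0,1]$ with
\begin{equation}\label{eq:slope}
\omega(a+\mu,\,b,\,c-\mu)\le\sigma-\kappa\mu\qquad\text{for all }0\le\mu\le(c-a)/2 .
\end{equation}
Let $D=\lceil12/\kappa\rceil$. We choose a sufficiently small $\delta>0$, and then a $\gamma>0$ that is sufficiently small in terms of $\delta$. With $\Delta=m^{a-\gamma}$, the light columns take time $\tO(m^{\sigma-\gamma})$. The heavy instance has shape $(x,y,z)=(m^{a+\mu},m^{b+\gamma},m^{c-\mu})$ with $-\gamma\le\mu\le(c-a)/2$.

If $\mu\ge3\gamma/\kappa$, then by~\eqref{eq:slope} dense matrix multiplication has exponent at most $\sigma-2\gamma$.

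Otherwise $|\mu|=O(\gamma)$. We pass to $R\otimes\Z[\zeta_p]$, which is free of constant rank over $R$ and so costs a constant factor. Apply Lemma~\ref{lem:split} to the split from Lemma~\ref{lem:poly}, with $n=\Theta(m^\delta)$ and block shape $(x/x_0,\,y/n,\,z/n^{2-2/D})$. For small $\delta$ these three dimensions are at least $1$. The costs are as follows.
\begin{itemize}
\item Constructing the split, encoding, decoding and the term $mf$ take time $n^{O(1)}(m+xy+xz)$. This is $m^{\max\{1,r\}+O(\delta)}$, which is $O(m^{\sigma-\delta})$ for small $\delta$.
\item The private products take time $\tO(m\,q\,x/x_0)\le m^{\sigma-\eps_D\delta+O(\gamma)}$.
\item By Lemma~\ref{lem:pack}, the shared products reduce to $n^{4/D+o(1)}$ dense products whose shape is at most $(nx,\,y,\,z/n^{1-2/D})$, up to constant factors. By~\eqref{eq:slope} their total exponent is at most
\[
\omega(a+\delta,\,b,\,c-\delta)+6\delta/D+O(\gamma)\le\sigma-\kappa\delta/2+O(\gamma).
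\]
\end{itemize}
So the input-sparse problem has exponent less than $\sigma$, and Lemma~\ref{lem:dens} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
Define $\sigma,a,b,c$ as in the previous proof. By Fact~\ref{fact:dense}, $\omega(r/2,b,r/2)$ is at most $r$ if $b\le r/4$, and at most $(b+r/4)^2/b$ otherwise.

Let $0<r<24/17$. Since $\sigma\ge1+r/3$ we have $b\le1-r/3$, and thus
\[
\omega(r/2,b,r/2)\le\frac{(1-r/12)^2}{1-r/3}<1+r/3\le\sigma .
\]
The strict inequality is equivalent to $r<24/17$. So~\eqref{eq:star} holds and Theorem~\ref{thm:rings} applies. As $\sigma(r)\le\bs(r)$, this proves both claims in this range.

Now let $24/17\le r<\varphi$. If $\sigma(r)<\bs(r)$, then the algorithm of~\cite{Graia} already has an exponent below $\bs(r)$. Otherwise $\sigma=\omega(a,b,c)=\bw(a,b,c)$, and we verify~\eqref{eq:star}. We first claim that $(a,b,c)$ is not in the first case of Fact~\ref{fact:dense}. Suppose it is.
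\begin{itemize}
\item If $a$ is smallest, then $\sigma=b+c$, so $\sigma=1+r/3$. The condition $a(b+c)\le bc$ then reads $r\le1$.
\item If $b$ is smallest, then $\sigma=a+c=r$. The condition $b(a+c)\le ac$ then reads $r\ge\varphi$.
\item If $c$ is smallest, then $\sigma=a+b=1$.
\end{itemize}
All three are impossible. Hence $ac<br$ and
\[
\sigma=\frac{(br+ac)^2}{4b\cdot ac}>r .
\]
This proves~\eqref{eq:star} if $b\le r/4$. Let $b>r/4$. We have $a\ne c$, since otherwise $\omega(a,b,c)=\sigma=a+b+c$. So $ac<r^2/4<br$. The function $u\mapsto(br+u)^2/(4bu)$ is strictly decreasing on $(0,br]$. Its value is $\sigma$ at $u=ac$ and $(b+r/4)^2/b$ at $u=r^2/4$. This proves~\eqref{eq:star}.
\end{proof}

\section{Conclusions and Open Problems}\label{sec:concl}

\paragraph{The True Exponent.}
We do not determine the complexity of sparse matrix multiplication, and we have no reason to believe that $1.33$ is optimal. After the heavy/light step our algorithms use the sparsity of only one factor. They give nothing new when the output is square, which is the case with exponent $\tau(r)$. The natural goal is therefore time $\IN^{\tau(r)+\eps}$ for all $r$, which would give $O(m^{1.295})$ in the fully sparse setting. We were not able to prove this. Since $\tau(r)\ge1+r/4$, Theorem~\ref{thm:small} reaches the goal to first order as $r\to0$.

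\paragraph{Characteristic Zero.}
Lemma~\ref{lem:sep} needs a finite field. For real or complex matrices with unit-cost arithmetic we obtain $O(m^{4/3-\eps})$ from Corollary~\ref{cor:range}, but not the exponents of Theorems~\ref{thm:main} and~\ref{thm:small}. Is there an equally efficient local separation in characteristic zero?

\end{document}
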